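\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{notation}[thrm]{Notation}

\newcommand{\G}{\boldsymbol{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
All positive entire solutions of the Yamabe equation are determined on every group of Iwasawa type and on every group of Heisenberg type whose first layer has dimension greater than $64$. No integrability or decay is assumed. In particular, the conjecture of Garofalo and Vassilev is proved for all but finitely many groups of Heisenberg type. The main tool is a divergence formula of Jerison--Lee type which does not require the $J^2$ condition.
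\end{abstract}

\title[The Yamabe equation on groups of Heisenberg type]
{A divergence formula and the Yamabe equation on groups of Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Riemannian, CR and quaternionic contact (qc) Yamabe problems each have a flat model, on which the problem becomes a critical semilinear equation. In the Euclidean case its positive solutions were found by Obata \cite{Ob} and, with no condition at infinity, by Caffarelli, Gidas and Spruck \cite{CGS}. The other two models belong to Kaplan's class of groups of Heisenberg type \cite{K}, which is the setting of this paper.

Let $J_1,\dots,J_k$ be skew-symmetric $m\times m$ matrices with $J_sJ_{s'}+J_{s'}J_s=-2\delta_{ss'}$. The associated group of Heisenberg type is $\G=\mathbb R^m\times\mathbb R^k$ with the left-invariant fields
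\[
T_s=\partial_{t_s},\qquad X_c=\partial_{x_c}+\tfrac12\sum_s(J_sx)_c\,T_s,\qquad [X_c,X_d]=\sum_s\ip{J_se_c}{e_d}T_s .
\]
With $\triangle=\sum X_c^2$, $Q=m+2k$ and $2^*=2Q/(Q-2)$, the Yamabe equation is
\begin{equation}\label{e:Yamabe}
-\triangle u\ =\ \frac{m(Q-2)}{4}\,u^{2^*-1},\qquad u>0 .
\end{equation}
It is solved by the \emph{bubbles}, that is, by the left translates of
\begin{equation}\label{e:bubble}
U_\lambda(x,t)\ =\ \Big(\frac{\lambda}{(\lambda+|x|^2/4)^2+|t|^2}\Big)^{(Q-2)/4},\qquad \lambda>0 .
\end{equation}
Garofalo and Vassilev \cite{GV} conjectured that there are no other solutions of finite energy.

The group is of \emph{Iwasawa type} if it satisfies the $J^2$ condition of \cite{CDKR}: $J_sJ_{s'}x$ lies in the span of $J_1x,\dots,J_kx$ for all $x$ and $s\neq s'$. These are the complex, quaternionic and octonionic Heisenberg groups. The complex case of the conjecture is the theorem of Jerison and Lee \cite{JL}. In the quaternionic case, Ivanov, Minchev and Vassilev \cite[Theorem 1.2]{IMV} classified the solutions on the qc sphere under an additional hypothesis, such as integrability of the vertical space. They removed that hypothesis in \cite{IMV1,IMV2}. The octonionic case is due to Lin \cite{Lin}.

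After the work \cite{CLMR,FV}, the assumption of finite energy was removed in the complex case by J.~Li \cite{Li} and, independently, by Li, Liu and Ma (see the account in \cite{LS}). Li and Shi \cite{LS} then removed it in the quaternionic case. Outside the Iwasawa class, Q.~Yang \cite{QY} showed that the bubbles are extremals of the Folland--Stein inequality, and Z.~Yang \cite{ZY} showed that they are non-degenerate and are the only extremals up to constant factors. To our knowledge the conjecture has not been established on any group that is not of Iwasawa type.

Our main result is the following.

\begin{thrm}\label{t:main}
Let $\G$ be a group of Heisenberg type. Suppose that one of the following two conditions holds:
\begin{enumerate}[a)]
\item $\G$ is of Iwasawa type;
\item $m>64$.
\end{enumerate}
Then every smooth positive solution of \eqref{e:Yamabe} on $\G$ is a bubble.
\end{thrm}

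Non-trivial non-negative weak solutions of finite energy are smooth and positive \cite{GV0,GV}, and there are only finitely many groups of Heisenberg type with $m\le 64$. Hence we obtain the next Corollary.

\begin{cor}
The Garofalo--Vassilev conjecture holds on all but finitely many groups of Heisenberg type. On these groups it remains true without the assumption of finite energy.
\end{cor}

Part a) is new for the octonionic Heisenberg group. For the quaternionic groups it recovers \cite{LS} and therefore, through the Cayley transform, the sphere theorems of \cite{IMV,IMV1,IMV2}. Part b) covers every dimension $k$ of the center.

The proofs in the Iwasawa case rest on divergence formulas. Without the $J^2$ condition there is no conformal inversion, and the natural extension of the Jerison--Lee formula acquires a term of no sign, see \eqref{e:JL}. Our second main result, Theorem~\ref{t:div}, is a formula free of such terms on every group with $m>4$. It is found by comparing a solution at each point with the bubble having the same $1$-jet there. Its right-hand side is an explicit quadratic form in the derivative of this osculating bubble.

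We do not obtain the full conjecture. For the groups with $8\le m\le 64$ that are not of Iwasawa type, the only missing step is the positivity of that quadratic form, which we prove only for $m>64$. For the one remaining group, $m=4$, $k=2$, a coefficient of the formula has a pole.

The osculating bubble is an analogue of Epstein's envelope of horospheres \cite{Ep}. Searching for an identity among invariant vector fields is in the spirit of Ma, Ou and Wu \cite{MOW}. The treatment of infinite energy follows the strategy of \cite{Li,LS}, which isolates the bubbles by a convexity argument and then quantizes the defect. The cut-off estimates are of the kind used in \cite{CLMR,FV}.

\medskip
\textbf{Organization of the paper}: Section 2 introduces the osculating bubble and its structure equations. In Section 3 we prove the divergence formula and the positivity of its right-hand side. Section 4 shows that the bubbles are isolated among entire solutions. The proof of Theorem~\ref{t:main} is completed in Section 5.

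\begin{notation}
\begin{enumerate}[a)]
\item We put $N=(Q-2)/2$ and $\kappa=k-1$. The indices $s,j,l$ run over $1,\dots,k$, the index $\alpha$ over $0,\dots,k$, and $c$ over $1,\dots,m$. Repeated indices are summed.
\item Horizontal vectors and $1$-forms are identified with elements of $\mathbb R^m$. The symbols $\nabla$ and $\dv$ denote the horizontal gradient and divergence. We write $(Y\otimes Z)v=\ip ZvY$ and $Y\wedge Z=Z\otimes Y-Y\otimes Z$.
\item We set $J_0=Id$ and $J_\xi=\xi_\alpha J_\alpha$ for $\xi\in\mathbb R^{k+1}=\mathbb R\mathbf e_0\oplus\mathbb R^k$. A bar denotes the transpose.
\item $B(\xi,R)$ is the ball of the gauge $|(x,t)|=(|x|^4/16+|t|^2)^{1/4}$, which defines a distance \cite{Cy}, and $B_R=B(0,R)$.
\end{enumerate}
\end{notation}

\section{The osculating bubble}

\subsection{The first jet}
Let $u$ be a solution of \eqref{e:Yamabe} and write $u=h^{-N/2}$. Define
\[
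w=\nabla\log h,\quad \rho=|w|^2,\quad a=g_0=\frac1h+\frac\rho4,\quad \beta_s=g_s=\tfrac12T_s\log h,\quad g=g_\alpha J_\alpha,\quad r^2=g_\alpha g_\alpha .
\]
Thus $\rho<4a\le4r$, and \eqref{e:Yamabe} reads
\begin{equation}\label{e:eq}
\dv w=\frac mh+\frac N2\rho=ma+\frac\kappa2\rho .
\end{equation}
For $U_\lambda$ put $z=(\lambda+|x|^2/4,\,t)\in\mathbb R^{k+1}$. Then
\begin{equation}\label{e:jet}
\nabla z_\alpha=\tfrac12J_\alpha x,\qquad g_\alpha=z_\alpha/|z|^2,\qquad w=gx,\qquad \lambda^{-1}=hr^2 .
\end{equation}
These relations determine $\lambda,x,t$ smoothly from $h,w,\beta$. Hence, for each $\xi\in\G$, taking the $1$-jet at $\xi$ is a diffeomorphism from the manifold $\mathcal B$ of bubbles onto the space of $1$-jets of positive functions. Let $\Phi(\xi)\in\mathcal B$ be the bubble with the same $1$-jet as $u$ at $\xi$.

A function $F$ of the $1$-jet is a function on $\G\times\mathcal B$, which we evaluate on the graph of $\Phi$. Its differential splits as $dF=d^0F+\delta F$. Here $d^0$ differentiates with the bubble frozen, and $\delta F=d_{\mathcal B}F\circ d\Phi$. By construction $\delta h=0$. Put
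\[
\E=\delta w|_{\mathbb R^m},\qquad G_\alpha=\delta g_\alpha,\qquad G_\beta=\beta_sG_s,\qquad B=J_sG_s,\qquad |G|^2=\sum_\alpha|G_\alpha|^2 .
\]
In algebraic expressions and norms, $G_\alpha$ stands for the horizontal part of this $1$-form.

The skew part of $\nabla w$ is $J_\beta$ and its trace is given by \eqref{e:eq}. Both depend only on the $1$-jet, so $\E$ is \emph{symmetric and trace-free}. In particular, $\tr(A\E)=0$ whenever $A$ is a scalar plus a skew-symmetric matrix. Since the $T_s$ are central, we also have
\begin{equation}\label{e:sym}
G_0=\tfrac12\E w,\quad \delta\rho=4G_0,\quad \delta_{T_s}w=2G_s,\quad G_0(T_s)=G_s(w),\quad G_s(T_{s'})=G_{s'}(T_s).
\end{equation}

\begin{lemma}\label{l:rigid}
If $\E$ and $|G|$ vanish on $\G$, then $u$ is a bubble.
\end{lemma}
\begin{proof}
The forms $\delta h$, $\delta w$, $\delta\beta$ vanish on horizontal vectors, hence so does $d\Phi$. The horizontal fields are bracket generating, so $\Phi$ is constant.
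\end{proof}

\subsection{The structure equations}
Let $\nu=(g_\alpha)/r$ and let $\zeta=\mathbf e_0-\nu_0\nu\in\nu^\perp$. Choose a local orthonormal frame $f_j=f_j(\nu)$ of $\nu^\perp$, and write $\zeta_j=\ip\zeta{f_j}$, $d\nu_j=\ip{d\nu}{f_j}$. The matrices $I_j=J_{f_j}\bar J_\nu$ are anticommuting orthogonal complex structures. Set
\begin{gather*}
I_{jl}=I_jI_l+\delta_{jl},\qquad I_\zeta=\zeta_jI_j,\qquad I_{\zeta j}=\zeta_lI_{lj},\qquad E_j=I_jw,\qquad E_\zeta=I_\zeta w,\qquad F_j=I_{\zeta j}w,\\
\gamma_j=\delta\nu_j,\qquad\gamma_\zeta=\zeta_j\gamma_j,\qquad\gamma_\nu=\delta r/r,\qquad U_j=I_j\E-I_{jl}w\otimes\gamma_l .
\end{gather*}
Note that $rI_\zeta=-J_\beta$.

All the identities below are homogeneous under dilations and do not depend on the frame. We therefore compute at a point where $r=1$ and $df_j=-\nu\,d\nu_j$. There $g=a-I_\zeta$ and $b:=|\zeta|^2=1-a^2$. For $d=d^0$ or $d=\delta$ we have
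\begin{equation}\label{e:frame}
d\zeta_j=-a\,d\nu_j,\qquad dI_j=-I_{jl}\,d\nu_l,\qquad dI_{lj}=I_l\,d\nu_j-I_j\,d\nu_l .
\end{equation}
Differentiating \eqref{e:jet} gives $\nabla^0g_\alpha=-\frac12g\bar J_\alpha w$ and
\begin{equation}\label{e:struct}
\begin{gathered}
\nabla^0r=-\tfrac12w,\qquad \nabla^0\nu_j=\tfrac12E_j,\qquad \nabla^0a=\tfrac12(E_\zeta-aw),\qquad\nabla^0\rho=(2a-\rho)w+2E_\zeta,\\
\nabla^0w=g+\tfrac12E_l\otimes E_l-\tfrac12w\otimes w,\qquad
\nabla^0E_j=I_jg-\tfrac12(E_j\otimes w+w\otimes E_j),\qquad \delta E_j=U_j .
\end{gathered}
\end{equation}
Consequently $\dv^0E_j=m\zeta_j$, $\dv^0E_\zeta=mb-\frac k2a\rho$ and $\dv^0F_j=0$.

We shall use the following scalars, each of which is linear in $d\Phi$:
\begin{gather*}
\ell=\E(E_j,E_j),\qquad q=\E(E_j,F_j)+\ip{F_j}{E_l}\gamma_j(E_l),\qquad\Gamma=\gamma_j(E_j),\qquad\Gamma'=\gamma_j(F_j),\\
\pi_1=\gamma_\nu(w),\qquad\pi_2=\gamma_\zeta(w),\qquad\pi_3=\gamma_\nu(E_\zeta),\qquad\pi_4=\gamma_\zeta(E_\zeta).
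\end{gather*}
The matrix $\ip{F_j}{E_l}$ is skew-symmetric.

Rotate the center so that $\beta=|\beta|\mathbf e_1$, and take $f_1=|\beta|\mathbf e_0-a\mathbf e_1$ and $f_j=\mathbf e_j$ for $j\ge2$. In these \emph{adapted bases} $I_1=-J_1$, while $I_s=J_s\bar g$, $J_s=aI_s+I_{\zeta s}$ and $\gamma_s=G_s$ for $s\ge2$. It follows that
\begin{equation}\label{e:dict}
\begin{gathered}
G_0=a\gamma_\nu+\gamma_\zeta,\qquad G_\beta=b\gamma_\nu-a\gamma_\zeta,\qquad
G_s\otimes J_s=\gamma_j\otimes(aI_j+I_{\zeta j})-\gamma_\nu\otimes I_\zeta,\\
B(w)=\pi_3-a\Gamma-\Gamma',\qquad B(E_\zeta)=a\Gamma'-b\Gamma-b\pi_1+a\pi_2+\pi_4 .
\end{gathered}
\end{equation}

In the same bases put $K=a\sum_{s\ge2}G_s(T_s)-\gamma_1(T_1)$ and $K'=b\sum_{s\ge2}G_s(T_s)$. For any vectors $Y,Z$, the matrix $\ip{J_sY}{J_{s'}Z}-\delta_{ss'}\ip YZ$ is skew-symmetric, whereas $G_s(T_{s'})$ is symmetric. Hence for every $v\in\mathbb R^m$
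\begin{equation}\label{e:vert}
\ip{J_sv}{I_jv}\gamma_j(T_s)=|v|^2K,\qquad
\ip{J_sv}{I_{\zeta j}v}\gamma_j(T_s)=\ip{J_sI_\zeta v}{I_jv}\gamma_j(T_s)=|v|^2K' .
\end{equation}

Finally, $U_j=I_j(\E-E_l\otimes\gamma_l)-w\otimes\gamma_j$ and $I_jI_\zeta=-I_{\zeta j}-\zeta_j$. These give
\begin{equation}\label{e:U}
\begin{gathered}
\ip w{U_jv}=-\E(E_j,v),\qquad\ip{E_j}{U_jv}=2kG_0(v),\qquad\zeta_j\tr U_j=-\Gamma',\\
\ip{E_\zeta}{U_jE_j}=q+2G_0(E_\zeta),\qquad\ip{F_j}{U_jw}=\kappa\rho\pi_2-2\kappa G_0(E_\zeta).
\end{gathered}
\end{equation}

\subsection{Basic divergences}

\begin{lemma}\label{l:bianchi}
We have
\[
\dv\E=2NG_0+3B-\tfrac12(E_l\tr U_l+U_lE_l),\qquad \dv G_s=NG_s(w)-\tfrac12(G_0-B)(J_sw).
\]
\end{lemma}
\begin{proof}
Differentiating \eqref{e:eq} and commuting derivatives gives
\[
\triangle w=\nabla\dv w+4J_s\nabla\beta_s,\qquad\triangle\beta_s=-m\beta_s/h+N\ip w{\nabla\beta_s}.
\]
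Insert $\nabla w=\nabla^0w+\E$ and $\nabla\beta_s=\frac12gJ_sw+G_s$. The terms free of $\delta$ depend only on the $1$-jet, and they cancel because the bubbles are solutions. For the remaining terms use
\begin{gather*}
\delta(ma+\tfrac\kappa2\rho)=2NG_0,\qquad (\delta_{e_c}\nabla^0w)e_c=B+\tfrac12(E_l\tr U_l+U_lE_l),\\
\tr\delta(gJ_sw)=(G_0-B)(J_sw).\qedhere
\end{gather*}
\end{proof}

\begin{lemma}\label{l:null}
Let $F$ be a function and $A$ a skew-symmetric matrix function of the $1$-jet. Put $\dv^0A=(X_c^0A)e_c$ and $T^A=\frac12\ip{J_se_c}{Ae_c}T_s$. Then
\begin{equation}\label{e:null}
\dv(-A\,\delta F)=\delta F(\dv^0A)+\delta F(T^A)+\tr\big(\delta(\nabla^0F)\,A\big)\ +\ \delta F\big((\delta_{e_c}A)e_c\big).
\end{equation}
\end{lemma}
\begin{proof}
The left-hand side equals $\delta F((X_cA)e_c)+(X_c\delta F)(Ae_c)$. In coordinates $y^i$ on $\mathcal B$ we have $\delta F=\sum_iF_i\,d\Phi^i$, where $F_i=\partial F/\partial y^i$. Applying $X_c^0$ to $F_i$ produces the trace term. Applying $\delta$ to $F_i$ contributes nothing, since $F_{ii'}$ is symmetric. The second derivatives of $\Phi^i$ enter only through $\frac12\ip{Ae_c}{e_d}[X_c,X_d]=T^A$.
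\end{proof}

The first three terms in \eqref{e:null} are linear in $d\Phi$, and the last is quadratic. For $A=Y\wedge Z$ we have
\[
\dv^0A=(\dv^0Y)Z-(\dv^0Z)Y+\nabla^0_YZ-\nabla^0_ZY,\qquad T^A=\ip{J_sY}{Z}T_s .
\]
Taking $A=Z\wedge e_c$ and $F=\ip Z{e_c}$ and summing over $c$, we obtain
\begin{multline}\label{e:ZZ}
\dv\big(Z\tr\delta Z-(\delta Z)Z\big)=(\dv^0Z)\tr\delta Z-\delta_Z(\dv^0Z)+\tr\delta(\nabla^0_ZZ)\\
-2\tr(\nabla^0Z\,\delta Z)+\ip{J_sZ}{\delta_{T_s}Z}\ +\ (\tr\delta Z)^2-\tr\big((\delta Z)^2\big).
\end{multline}

\section{The divergence formula}

Write $\{A_j\}=-A_j\gamma_j$ and consider the horizontal vector fields
\begin{gather*}
W_1=aG_0,\quad W_2=G_\beta,\quad W_3=-\E J_\beta w,\quad W_4=J_\beta G_0,\quad W_5=(J_\beta J_s+\beta_s)G_s,\\
W_6=a(E_j\tr U_j-U_jE_j),\quad W_7=a\{w\wedge E_j\},\quad W_8=a\rho\{I_j\},\\
W_9=r\{w\wedge F_j\},\quad W_{10}=r\{E_\zeta\wedge E_j\},\quad W_{11}=r\rho\{I_{\zeta j}\}.
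\end{gather*}
They do not depend on the frame $f_j$, and they are smooth because $r>0$. Let $\mu=h^{1-N}$. By Lemmas~\ref{l:bianchi} and \ref{l:null}, each of these fields satisfies
\[
\mu^{-1}\dv(\mu W)=\dv W-(N-1)\ip wW=L(W)+S(W),
\]
where $L(W)$ is linear in $d\Phi$ and $S(W)$ is a quadratic form in $\E$ and the $G_\alpha$. The forms $S$ are listed in Section~\ref{ss:pos}.

\begin{thrm}\label{t:div}
Let $u$ be a solution of \eqref{e:Yamabe} on a group of Heisenberg type.
\begin{enumerate}[a)]
\item If $\G$ is of Iwasawa type, let $V=W_1+3W_2+W_3$.
\item If $m>4$, let
\begin{multline*}
V=QW_1+(Q+2)W_2+(1-\epsilon)W_3+2(1+\epsilon)W_4-6W_5\\+W_6+\epsilon(W_7-W_8)+\chi(W_9-W_{11})+\psi W_{10},
\end{multline*}
where $\epsilon=\dfrac{2\kappa}{m-2}$, $\chi=\dfrac{2(2-\epsilon)}{m-4}$ and $\psi=2-\epsilon+\chi$.
\end{enumerate}
In both cases $\dv(\mu V)=\mu\,S(V)$.
\end{thrm}

\subsection{Proof of Theorem~\ref{t:div}}
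We have to show that $L(V)=0$. We compute $L(W_i)$ in three steps and then add up.

\medskip\noindent\textbf{Step 1} [$W_1,\dots,W_5$]
We have $W_1=\frac12\E(aw)$ and $W_3=\E(rE_\zeta)$. Lemma~\ref{l:bianchi}, \eqref{e:struct}, \eqref{e:U} and the identity $gJ_s=J_s\bar g-2\beta_s$ give
\begin{align*}
L(W_1)&=\tfrac12a\ell+\tfrac32aB(w)+\tfrac12G_0(E_\zeta),\\
L(W_2)&=-\tfrac12aB(w)-B(E_\zeta)+\tfrac12G_0(E_\zeta),\\
L(W_3)&=-\tfrac12(a\ell+q-\rho\Gamma')+3B(E_\zeta)-2G_0(E_\zeta).
\end{align*}
Therefore, on every group of Heisenberg type,
\begin{equation}\label{e:JL}
L(W_1+3W_2+W_3)=\tfrac12(\rho\Gamma'-q).
\end{equation}
In adapted bases $F_1=0$ and $F_j=-J_\beta J_j\bar gw$ for $j\ge2$. So under the $J^2$ condition $\rho F_j=\ip{F_j}{E_l}E_l$. The coefficients are skew-symmetric, hence $\E(E_j,F_j)=0$ and $q=\rho\Gamma'$. This proves a).

For $W_4$ apply \eqref{e:null} with $A=-J_\beta$ and $F=a$. Since $J_sgJ_s=-ka+(k-2)J_\beta$, the three linear terms are
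\[
\tfrac k2aG_0(w)+\tfrac{k-2}2G_0(E_\zeta),\qquad-\tfrac m2G_\beta(w),\qquad-\tfrac12G_0(E_\zeta)-\tfrac12B(E_\zeta)-G_\beta(w).
\]
For $W_5$ take $A=-J_\beta J_s-\beta_s$ and $F=\beta_s$, and sum over $s$. The three terms are
\[
\tfrac\kappa2aB(w)+\tfrac{k-3}2B(E_\zeta)-G_\beta(w),\qquad0,\qquad\tfrac{k-3}2B(E_\zeta)-\tfrac\kappa2G_0(E_\zeta)+(k-2)G_\beta(w).
\]
The middle one vanishes by the symmetry of $G_s(T_{s'})$. Since $\ip w{W_4}=G_0(E_\zeta)$ and $\ip w{W_5}=B(E_\zeta)+G_\beta(w)$, we get
\begin{align*}
L(W_4)&=\tfrac k2aG_0(w)-\tfrac{m+\kappa}2G_0(E_\zeta)-\tfrac{m+2}2G_\beta(w)-\tfrac12B(E_\zeta),\\
L(W_5)&=\tfrac\kappa2\big(aB(w)-G_0(E_\zeta)\big)-\tfrac{m+2}2\big(B(E_\zeta)+G_\beta(w)\big).
\end{align*}

\medskip\noindent\textbf{Step 2} [$W_6$]
Let $L_0(W)$ be the linear part of $\dv W$. By \eqref{e:struct},
\begin{equation}\label{e:weights}
\begin{gathered}
L(rW)=L_0(W)-\tfrac{Q-3}2\ip wW,\qquad L(aW)=aL(rW)+\tfrac12\ip{E_\zeta}W,\\
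L_0(\rho W)=\rho L_0(W)+(2a-\rho)\ip wW+2\ip{E_\zeta}W .
\end{gathered}
\end{equation}
Put $Z_\alpha=(f_j)_\alpha E_j$. Then $W_6=aW$ with $W=Z_\alpha\tr\delta Z_\alpha-(\delta Z_\alpha)Z_\alpha$. For $d=d^0$ or $d=\delta$ we have $dZ_\alpha=(f_j)_\alpha dE_j-\nu_\alpha E_j\,d\nu_j$. For arbitrary $r$,
\[
\dv^0Z_\alpha=m(r\delta_{\alpha0}-a\nu_\alpha)-\tfrac k2\rho\nu_\alpha,\qquad
\nabla^0_{Z_\alpha}Z_\alpha=-kaw+(k-2)J_\beta w-\tfrac k2\rho w .
\]
We also use $I_jI_lI_j=(k-2)I_l$ and $I_jI_{ll'}I_j=(4-k)I_{ll'}$. Summed over $\alpha$, the five linear terms of \eqref{e:ZZ} are, in order,
\begin{align*}
&-m\Gamma'+\tfrac k2\rho\Gamma,\\
&(ma+\tfrac k2\rho)\Gamma-m\pi_3,\\
&-3kG_0(w)-(k-2)B(w),\\
&-\ell+2kG_0(w)-\rho\Gamma-2\kappa a\Gamma-2(k-3)\Gamma'+2\kappa\pi_2,\\
&\kappa\rho K+2(k-2)(\pi_3-a\Gamma)+2(k-4)\Gamma'.
\end{align*}
In the last line we used $\delta_{T_s}E_j=2I_jG_s-I_{jl}w\,\gamma_l(T_s)$, together with \eqref{e:dict} and \eqref{e:vert}. Adding up,
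\[
L_0(W)=-\ell+\kappa\rho(\Gamma+K)+(m-3k+4)a\Gamma+(k-m-4)\Gamma'-ka\pi_1+(k-2)\pi_2+(k-m-2)\pi_3 .
\]
By \eqref{e:U}, $\ip wW=\ell$ and $\ip{E_\zeta}W=-\rho\Gamma'-q-2G_0(E_\zeta)$.

\medskip\noindent\textbf{Step 3} [$W_7,\dots,W_{11}$]
We have $\{A_j\}=-(f_j)_\alpha A_j\,\delta\nu_\alpha$, with $\nabla^0\nu_\alpha=\frac12Z_\alpha$ and $\nu_\alpha\delta\nu_\alpha=0$. Lemma~\ref{l:null} therefore gives
\[
L_0(\{A_j\})=\gamma_j(\dv^0A_j)+\gamma_j(T^{A_j})+\tfrac12\tr(U_jA_j).
\]
From \eqref{e:frame} and \eqref{e:struct} we find
\begin{align*}
\dv^0(w\wedge E_j)&=(ma+\tfrac{k-3}2\rho)E_j-m\zeta_jw+2F_j,\\
\dv^0(w\wedge F_j)&=(ma+\tfrac{k-2}2\rho)F_j-2bE_j+2\zeta_jE_\zeta-\tfrac12\ip{F_j}{E_l}E_l,\\
\dv^0(E_\zeta\wedge E_j)&=(mb-\tfrac\kappa2a\rho)E_j-m\zeta_jE_\zeta-2aF_j,\\
\dv^0I_j&=\tfrac\kappa2E_j,\qquad\qquad\dv^0I_{\zeta j}=F_j-\tfrac\kappa2aE_j .
\end{align*}
The other quantities needed in \eqref{e:weights} follow from \eqref{e:vert} and \eqref{e:U}:
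\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
A_j&\gamma_j(T^{A_j})&\frac12\tr(U_jA_j)&\ip w{\{A_j\}}&\ip{E_\zeta}{\{A_j\}}\\\hline
w\wedge E_j&\rho K&-\frac12\ell-kG_0(w)&\rho\Gamma&-\rho\pi_2\\
I_j&\frac m2K&\frac\kappa2\Gamma&\Gamma&-\Gamma'-\pi_2\\
w\wedge F_j&\rho K'&-\frac12\E(E_j,F_j)+\kappa G_0(E_\zeta)-\frac\kappa2\rho\pi_2&\rho\Gamma'&\text{not needed}\\
E_\zeta\wedge E_j&\rho K'&\frac12q-\kappa G_0(E_\zeta)&0&\text{not needed}\\
I_{\zeta j}&\frac m2K'&\frac{k-2}2\Gamma'-\frac\kappa2\pi_2&\Gamma'&b\Gamma-\pi_4
\end{array}
\]

\medskip\noindent\textbf{Step 4} [The sum]
By \eqref{e:dict} and \eqref{e:weights}, each $L(W_i)$ is a combination of fifteen scalars. The coefficients are listed in the next two tables, in which omitted rows are zero.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
&a\ell&q&a\rho\Gamma&\rho\Gamma'&\rho\pi_2&a\rho K&\rho K'\\\hline
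W_1&\frac12&0&0&0&0&0&0\\
W_3&-\frac12&-\frac12&0&\frac12&0&0&0\\
W_6&-\frac{Q-1}2&-\frac12&\kappa&-\frac12&0&\kappa&0\\
W_7&-\frac12&0&-\frac{m+k}2&0&-\frac12&1&0\\
W_8&0&0&-\frac{m+1}2&-\frac12&-\frac12&\frac m2&0\\
W_9&0&-\frac12&0&-\frac{m+\kappa}2&-\frac\kappa2&0&1\\
W_{10}&0&\frac12&-\frac\kappa2&0&0&0&1\\
W_{11}&0&0&-\frac\kappa2&-\frac{m+\kappa}2&-\frac\kappa2&0&\frac m2
\end{array}
\]
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
&a^2\Gamma&b\Gamma&a\Gamma'&a^2\pi_1&b\pi_1&a\pi_2&a\pi_3&\pi_4\\\hline
W_1&-\frac32&0&-\frac32&0&0&0&2&\frac12\\
W_2&\frac12&1&-\frac12&0&1&-1&0&-\frac12\\
W_3&0&-3&3&0&-3&3&-2&1\\
W_4&0&\frac12&-\frac12&\frac k2&-\frac{m+1}2&\frac{m+k+1}2&-\frac{m+\kappa}2&-\frac{m+k}2\\
W_5&-\frac\kappa2&\frac{m+2}2&-\frac{m+k+1}2&0&0&0&0&-\frac{m+k+1}2\\
W_6&m-3k+4&0&k-m-4&-k&0&k-2&k-m-3&-1\\
W_7&m&0&2&-k&0&-m-k&0&0\\
W_8&2&0&-2&0&0&-2&0&0\\
W_9&0&-2&m&0&0&0&\kappa&k+1\\
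W_{10}&0&m&-2&0&0&0&-\kappa&-m-\kappa\\
W_{11}&0&2&2&0&0&0&0&-2
\end{array}
\]
In particular,
\[
\chi L(W_9+W_{10}-W_{11})=(2-\epsilon)(-\rho K'+2b\Gamma+2a\Gamma'-2\pi_4).
\]
Multiply each row by its coefficient in $V$, and use $Q=m+2k$, $\epsilon(m-2)=2\kappa$ and $\psi-\chi=2-\epsilon$. Each of the fifteen columns then sums to zero, which proves b). \qed

\subsection{Positivity}\label{ss:pos}
Define the \emph{defect density} of $u$ by
\[
\D=\mu\,\big(a|\E|^2+|G|^2\big).
\]

\begin{prop}\label{p:pos}
Let $V$ be as in Theorem~\ref{t:div}~a) if $\G$ is of Iwasawa type, and as in b) if $\G$ is not of Iwasawa type and $m>64$. There are constants $c,C>0$, depending only on $\G$, such that
\begin{equation}\label{e:H}
\dv(\mu V)\ge c\,\D,\qquad\mu|V|^2\le C\,r^2\,\D .
\end{equation}
\end{prop}

\begin{proof}
The second inequality is immediate from the definitions and $\rho\le4a\le4r$.

For the first, take $r=1$ and put $\sx=\sqrt a\,|\E|$, $\sy=|G|$, $\sz=|G_0|$ and $\sigma=|\zeta|$. Then
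\[
a^2+\sigma^2=1,\qquad|w||\E|\le2\sx,\qquad\sz\le\min(\sx,\sy),\qquad|\gamma_\nu|^2+\textstyle\sum_j|\gamma_j|^2=\sy^2 .
\]
The quadratic parts of the first five fields are
\begin{gather*}
S(W_1)=\tfrac12\sx^2+\sz^2,\qquad S(W_2)=\sy^2-\sz^2,\qquad S(W_3)=-\E(G_s,J_sw),\\
S(W_4)=-\ip B{G_0},\qquad S(W_5)=\sy^2-\sz^2-|B|^2 .
\end{gather*}
The vectors $J_sw$ are orthogonal, so $|S(W_3)|\le2\sx\sy'$ with $\sy'=(\sy^2-\sz^2)^{1/2}$. In case a) we obtain
\[
S(V)\ge\tfrac12\sx^2-2\sx\sy'+3\sy'^2+\sz^2,
\]
which is positive definite.

In case b) we have $k\ge2$. The number $m$ is a multiple of the dimension $d_k$ of an irreducible Clifford module. For $k=1,\dots,8$ these dimensions are $2,4,4,8,8,8,8,16$, and $d_{k+8}=16d_k$ \cite[Chapter I, \S5]{LM}. Hence $m>64$ implies $m\ge68$ and $m\ge8(k+1)$. Since $\psi=2(m-k-1)/(m-4)$, it follows that
\begin{equation}\label{e:const}
0<\epsilon<\tfrac14,\qquad0<\chi\le\tfrac1{16},\qquad\chi k\le\tfrac12,\qquad0<\psi\le2+\tfrac1{32},\qquad\psi^2<\tfrac{25}6 .
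\end{equation}

Put $\tau_j=\gamma_l(I_{jl}w)=-\tr U_j$ and $P=I_j\gamma_j$. Then $|P|^2\le k\sum|\gamma_j|^2$ and $\Gamma=-\ip Pw$. For a skew-symmetric matrix $A$ write $\widehat A=\rho A-w\wedge Aw$. If $A$ is an orthogonal complex structure, then $\widehat A$ has operator norm at most $\rho$. The quadratic terms of \eqref{e:null} and \eqref{e:ZZ} give
\begin{align*}
S(W_6)&=a|\tau|^2+a\Gamma^2-\tau_jG_0(E_j)+R_1,& S(W_7-W_8)&=2a\tau_j\gamma_j(w)+R_2,\\
S(W_{10})&=B(w)\Gamma+2\tau_j\gamma_j(E_\zeta)+R_3,& S(W_9-W_{11})&=R_4,
\end{align*}
where
\begin{align*}
R_1&=-a\tr(U_jU_j)-a\gamma_j(E_l)\gamma_l(E_j)-G_0(U_jE_j),\\
R_2&=-a\gamma_j(\E E_j)+2aG_0(P)-a\rho\big(|P|^2-\textstyle\sum|\gamma_j|^2\big)+G_0\big(\rho P+\Gamma w-\gamma_j(w)E_j\big),\\
R_3&=\gamma_j(J_sw)G_s(E_j)+\gamma_j(J_\beta\E E_j)-\E(P,E_\zeta),\\
R_4&=-\gamma_j\big(\E F_j+2I_{\zeta j}G_0+\widehat I_{\zeta j}\gamma_\nu-a\widehat I_{lj}\gamma_l-\widehat I_j\gamma_\zeta\big).
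\end{align*}
Each of the families $(E_l)$, $(F_l)$, $(J_sw)$ and, for fixed $j$, $(I_{jl}w)$ consists of mutually orthogonal vectors of length at most $|w|$. Hence
\[
a\sum|U_j|^2\le(\sqrt k\,\sx+2a\sqrt\kappa\,\sy)^2,\qquad|U_jE_j|\le\sqrt k\,(2\sx+4a\sy),\qquad|\rho P+\Gamma w|\le\rho|P| .
\]
With $2\sqrt{k\kappa}\le2k-1$, the Cauchy--Schwarz inequality yields
\begin{align*}
|R_1|&\le k\sx^2+4ka^2\sy^2+\big(2\sqrt k+a(4k-2+4\sqrt k)\big)\sx\sy,\\
|R_2|&\le4\kappa a^2\sy^2+6a(1+\sqrt k)\sx\sy,\\
|R_3|&\le4\sy^2+2\sigma(1+\sqrt k)\sx\sy,\\
|R_4|&\le4(k+\sqrt k)\sy^2+2\sigma(1+\sqrt k)\sx\sy .
\end{align*}

The fields $W_1,W_2,W_4,W_5$ contribute to $S(V)$ the sum
\[
\tfrac Q2\sx^2+(Q-4)\sy^2+4\sz^2+6|B|^2-2(1+\epsilon)\ip B{G_0}.
\]
In the terms containing $\Gamma$ and $\tau$ we complete the squares, using $\rho\le4a$ and \eqref{e:const}:
\begin{gather*}
a\Gamma^2+\psi B(w)\Gamma\ \ge\ -\psi^2|B|^2,\qquad (6-\psi^2)|B|^2-\tfrac52|B|\sz+4\sz^2\ \ge\ 3\sz^2,\\
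\begin{aligned}
a|\tau|^2+\tau_j\big[\gamma_j(2\psi E_\zeta+2\epsilon aw)-G_0(E_j)\big]\ &\ge\ -\big(2\sqrt{\psi^2\sigma^2+\epsilon^2a^2}\;\sy+\sz\big)^2\\
&\ge\ -(25\sigma^2+\tfrac38a^2)\sy^2-3\sz^2 .
\end{aligned}
\end{gather*}
Collecting all terms and using \eqref{e:const} again, we get
\[
S(V)\ge\tfrac m2\sx^2-c_1\sx\sy+(Q-4-c_2)\sy^2,
\]
where
\[
c_1=2+2\sqrt k+a(4k+5.5\sqrt k)+4.2\,\sigma(1+\sqrt k),\qquad c_2=5ka^2+25\sigma^2+12 .
\]
For positive $A,A'$ we have $aA+\sigma A'\le A+A'^2/(2A)$. Together with $k\le m/8-1$ and $m\ge68$ this gives
\begin{gather*}
c_1\le4k+7.5\sqrt k+6\le5.5k+16\le\tfrac78m,\\
Q-4-c_2\ge\min(m-3k-16,\ m-37)\ge\tfrac58m-13\ge\tfrac25m .
\end{gather*}
Thus $S(V)\ge m(\frac12\sx^2-\frac78\sx\sy+\frac25\sy^2)$, which is positive definite because $\frac{49}{64}<\frac45$.
\end{proof}

\section{Isolation of the bubbles}

In this section $\G$ is an arbitrary group of Heisenberg type. Put $p=2^*-1$, $c_0=m(Q-2)/4$ and $U=U_1$. Let $\mathcal G=\text{const}\cdot|\xi|^{2-Q}$ be the fundamental solution of $-\triangle$ \cite{K}. We use freely the Harnack inequality and the interior estimates for $\triangle$.

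A non-negative superharmonic function on $\G$ is the potential of its Riesz measure plus a non-negative constant \cite{BLU}. For a solution of \eqref{e:Yamabe} this constant is zero, since otherwise the potential of $u^p$ would diverge. Thus
\begin{equation}\label{e:green}
u=c_0\,\mathcal G*u^p,\qquad\text{where}\quad(\mathcal G*f)(\xi)=\int\mathcal G(\eta^{-1}\xi)f(\eta)\,d\eta .
\end{equation}

We need the following non-degeneracy theorem of Z.~Yang.

\begin{thrm}\cite[Theorem 1.2]{ZY}\label{t:ZY}
Let $\G$ be a group of Heisenberg type, and let $v$ belong to the completion of $C_c^\infty(\G)$ in the norm $\|\nabla v\|_{L^2}$. If $-\triangle v=pc_0U^{p-1}v$, then $v$ is a linear combination of the translation and dilation derivatives of $U$.
\end{thrm}

For the complex and quaternionic Heisenberg groups the next Proposition is due to \cite{Li,LS}. The use of the convex remainder in the proof is taken from those papers.

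\begin{prop}\label{p:isol}
If entire solutions $u_i$ of \eqref{e:Yamabe} converge in $C^\infty_{loc}$ to a bubble, then $u_i$ is a bubble for all large $i$.
\end{prop}

\begin{proof}
Apply a convergent sequence of translations and dilations. We may then assume that $u_i\to U$ and that $v_i=u_i-U$ has vanishing $1$-jet at points $\xi_i\to0$. Suppose, passing to a subsequence, that $v_i\not\equiv0$ for all $i$. Put $W=pc_0U^{p-1}$. By \eqref{e:green} and convexity,
\begin{equation}\label{e:lin}
v_i=\mathcal G*(Wv_i+F_i),\qquad F_i=c_0(u_i^p-U^p-pU^{p-1}v_i)\ge0 .
\end{equation}
The norm $\|v_i\|=\int U^p|v_i|$ and the integral $\int UF_i$ are finite, because $\int U^pu_i=\int Uu_i^p\le Cu_i(0)$.

The function
\[
Z=\partial_\lambda U_\lambda|_{\lambda=1}=\frac N2\,U\,\frac{|\xi|^4-1}{(1+|x|^2/4)^2+|t|^2}
\]
satisfies $Z=\mathcal G*(WZ)$ and $|Z|\le CU$, and $Z\ge cU$ outside $B_2$. Integrating \eqref{e:lin} against $WZ$ gives $\int ZF_i=0$. Since $F_i\ge0$, it follows that
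\[
\int UF_i\le C\int_{B_2}F_i\le C\sup_{B_2}|v_i|^2 .
\]
Now $v_i$ solves a linear equation whose potential is bounded in $C^\infty_{loc}$. Hence $\hat v_i=v_i/\|v_i\|$ is bounded in $C^\infty_{loc}$, and $\int UF_i=o(\|v_i\|)$.

Since $U^p\le C|\xi|^{-Q-2}$, for $R\ge1$ and all $\eta$ we have
\[
\int_{|\xi|>R}U^p(\xi)\,\mathcal G(\eta^{-1}\xi)\,d\xi\le CR^{-2}U(\eta).
\]
With \eqref{e:lin} this gives $\int_{|\xi|>R}U^p|\hat v_i|\le CR^{-2}$. So a subsequence of $\hat v_i$ converges, in $C^\infty_{loc}$ and in the norm $\|\cdot\|$, to a function $v$. This limit satisfies $\|v\|=1$ and $v=\mathcal G*(Wv)$, and its $1$-jet at $0$ vanishes.

The same tail estimate bounds the means of $|v|$ over dyadic annuli. As $W=O(|\xi|^{-4})$, interior estimates show that $v$ is bounded. Iterating $v=\mathcal G*(Wv)$ finitely many times gives $v=O(|\xi|^{2-Q})$, and then $\nabla v=O(|\xi|^{1-Q})$. By Theorem~\ref{t:ZY}, $v$ is tangent to $\mathcal B$ at $U$. But the $1$-jet at $0$ is a diffeomorphism on $\mathcal B$, so $v=0$. This contradicts $\|v\|=1$.
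\end{proof}

As a consequence, on a solution that is not a bubble the defect controls the energy. Write $f(R)=\int_{B_R}\D$.

\begin{lemma}\label{l:quant}
Let $u$ be an entire solution of \eqref{e:Yamabe} which is not a bubble. There are constants $M$ and $C$ such that for all $R,\varepsilon>0$
\begin{equation}\label{e:quant}
\int_{B_R}u^{2^*}\le C\varepsilon^2f(R+M\varepsilon)+CR^Q\varepsilon^{-Q}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\varsigma=u^{-1/N}$. We claim that for some $M$
\begin{equation}\label{e:defect}
\int_{B(\xi,M\varsigma(\xi))}\D\ \ge\ M^{-1}\varsigma(\xi)^{-2}\qquad\text{for all }\xi\in\G .
\end{equation}
Otherwise \eqref{e:defect} fails with $M=3i$ at some point $\xi_i$, for every $i$.

We use the doubling argument of \cite{PQS}. Start at $\xi_i$. Whenever the current point $\xi$ admits $\xi'\in B(\xi,i\varsigma(\xi))$ with $\varsigma(\xi')<\varsigma(\xi)/2$, move to $\xi'$. All these points stay in $B(\xi_i,2i\varsigma(\xi_i))$, so the process stops at some $\eta_i$, and $\varsigma_i:=\varsigma(\eta_i)\le\varsigma(\xi_i)$.

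The rescaled solutions $u_i(x,t)=\varsigma_i^Nu(\eta_i\cdot(\varsigma_ix,\varsigma_i^2t))$ satisfy $u_i(0)=1$ and $u_i\le2^N$ on $B_i$. The density $\D$ has homogeneous degree $Q+2$, so the defect of $u_i$ on $B_i$ is at most $1/(3i)$. A subsequence therefore converges in $C^\infty_{loc}$ to a positive solution with $\D=0$, which is a bubble by Lemma~\ref{l:rigid}. By Proposition~\ref{p:isol}, $u_i$ is a bubble for large $i$, and hence so is $u$. This contradiction proves \eqref{e:defect}.

If $\varsigma(\xi)\le\varepsilon$, then \eqref{e:defect} gives $\int_{B(\xi,M\varepsilon)}\D\ge M^{-1}\varepsilon^{-2}$. Integrating in $\xi$ we find
\[
|B_R\cap\{\varsigma\le\varepsilon\}|\le C\varepsilon^{Q+2}f(R+M\varepsilon).
\]
Since $u^{2^*}=\varsigma^{-Q}$, summing over the levels $2^{-i}\varepsilon$ yields \eqref{e:quant}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

The case $Q=4$ is the three-dimensional Heisenberg group, which is settled in \cite[Theorem 1.1]{CLMR}. So let $Q>4$. The hypotheses a) and b) will be used only through \eqref{e:H}.

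Suppose that $u$ is an entire solution which is not a bubble. Fix $R\le R_1<R_2\le2R$, and put $d=R_2-R_1$, $B'=B_{R_1+d/3}$ and $B''=B_{R_1+2d/3}$. The constants below do not depend on these radii. Multiplying \eqref{e:H} by the square of a cut-off function and integrating by parts gives
\begin{equation}\label{e:cacc}
f(R_1)\le Cd^{-2}\int_{B'}\mu r^2 .
\end{equation}

Next we estimate the right-hand side. From \eqref{e:eq}, \eqref{e:struct} and $\rho=4(a-1/h)$ we get
\begin{align*}
\mu^{-1}\dv(\mu\,aw)&=-(Q-4)a^2+2(m+k-2)\,a/h+G_0(w),\\
\mu^{-1}\dv(\mu J_\beta w)&=-m|\beta|^2+\tfrac k2a\rho-B(w).
\end{align*}
Hence, for a large constant $C_1$, the field $Y=C_1aw+J_\beta w$ satisfies
\[
\dv(\mu Y)\le\mu\big(-r^2+Ch^{-2}+C|G|r^{1/2}\big),\qquad|Y|\le Cr^{3/2}.
\]
Multiply by $\varphi^4$, where $\varphi=1$ on $B'$, $\varphi$ is supported in $B''$ and $|\nabla\varphi|\le C/d$. Integrating and using Young's inequality, we obtain for every $\theta\in(0,1)$
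\[
\int_{B'}\mu r^2\le\theta d^2\int_{B''}\mu|G|^2+C\int_{B''}\mu h^{-2}+C_\theta d^{-4}\int_{B''}\mu .
\]
Here $\mu h^{-2}=u^{2^*}$ and $\mu=(u^{2^*})^{(Q-4)/Q}$, so that $C_\theta d^{-4}\mu\le u^{2^*}+C'_\theta d^{-Q}$. Therefore
\begin{equation}\label{e:r2}
\int_{B'}\mu r^2\le\theta d^2f(R_2)+C\int_{B''}u^{2^*}+C_\theta R^Qd^{-Q},
\end{equation}
with $C$ independent of $\theta$.

Apply \eqref{e:quant} on $B''$ with $\varepsilon=\theta d$, where $M\theta\le1/3$. Combining the result with \eqref{e:cacc} and \eqref{e:r2}, and fixing $\theta$ small, we arrive at
\[
f(R_1)\le\tfrac12f(R_2)+CR^Q(R_2-R_1)^{-Q-2}\qquad\text{whenever }R\le R_1<R_2\le2R .
\]
Iterate this along the radii $(2-\vartheta^i)R$, $i\ge0$, where $\vartheta<1$ and $2\vartheta^{Q+2}>1$. Since $f(2R)$ is finite, it follows that $f(R)\le CR^{-2}$.

Letting $R\to\infty$ gives $\D\equiv0$. By Lemma~\ref{l:rigid}, $u$ is a bubble. This contradiction completes the proof. \qed

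\begin{thebibliography}{CLMR}
\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.
\bibitem[CGS]{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem[CLMR]{CLMR} G. Catino, Y. Y. Li, D. Monticelli, A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.
\bibitem[CDKR]{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi, F. Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. 87 (1991).
\bibitem[Cy]{Cy} J. Cygan, \emph{Subadditivity of homogeneous norms on certain nilpotent Lie groups}, Proc. Amer. Math. Soc. 83 (1981).
\bibitem[Ep]{Ep} C. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic $3$-space}, preprint, 1984.
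\bibitem[FV]{FV} J. Flynn, J. V\'etois, \emph{Liouville-type results for the CR Yamabe equation in the Heisenberg group}, arXiv:2310.14048.
\bibitem[GV1]{GV0} N. Garofalo, D. Vassilev, \emph{Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups}, Math. Ann. 318 (2000).
\bibitem[GV2]{GV} N. Garofalo, D. Vassilev, \emph{Symmetry properties of positive entire solutions of Yamabe-type equations on groups of Heisenberg type}, Duke Math. J. 106 (2001).
\bibitem[IMV1]{IMV} S. Ivanov, I. Minchev, D. Vassilev, \emph{Quaternionic contact Einstein structures and the quaternionic contact Yamabe problem}, Mem. Amer. Math. Soc. 231 (2014).
\bibitem[IMV2]{IMV1} S. Ivanov, I. Minchev, D. Vassilev, \emph{Extremals for the Sobolev inequality on the seven-dimensional quaternionic Heisenberg group and the quaternionic contact Yamabe problem}, J. Eur. Math. Soc. 12 (2010).
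\bibitem[IMV3]{IMV2} S. Ivanov, I. Minchev, D. Vassilev, \emph{Solution of the qc Yamabe equation on a 3-Sasakian manifold and the quaternionic Heisenberg group}, arXiv:1504.03142.
\bibitem[JL]{JL} D. Jerison, J. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).
\bibitem[K]{K} A. Kaplan, \emph{Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms}, Trans. Amer. Math. Soc. 258 (1980).
\bibitem[LM]{LM} H. B. Lawson, M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.
\bibitem[Li]{Li} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.
\bibitem[LS]{LS} J. Li, B. Shi, \emph{Positive entire solutions of Yamabe equations on the quaternionic Heisenberg group}, arXiv:2612.19819.
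\bibitem[Lin]{Lin} D. Lin, \emph{Classification of finite energy positive solutions to Yamabe-type equation on the fifteen dimensional octonionic Heisenberg group}, arXiv:2609.17072.
\bibitem[MOW]{MOW} X.-N. Ma, Q. Ou, T. Wu, \emph{Jerison--Lee identity and semi-linear subelliptic equation on CR manifold}, arXiv:2311.16428.
\bibitem[Ob]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).
\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).
\bibitem[QY]{QY} Q. Yang, \emph{The optimal constant in the $L^2$ Folland--Stein inequality on the H-type group}, arXiv:2301.03332.
\bibitem[ZY]{ZY} Z. Yang, \emph{Extremals and stability for the Folland--Stein inequality on H-type groups}, arXiv:2609.30531.
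\end{thebibliography}

\end{document}
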